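# Regular transducers without origin information

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a string-to-string function $f$ is regular if and only if it has finite rank. This means that, after colouring prefixes and suffixes with finitely many colours, $f(uv)$ is a concatenation of boundedly many strings, each depending only on $u$ or only on $v$. The result removes origin information from Bojańczyk's machine independent characterisation. It also proves the conjecture of Yaghoubi, Bojańczyk, Lopez and Stefański that protocols with constant communication compute exactly the regular functions. The characterisation remains true when the pieces are elements of a free group and may cancel.

---

The regular string-to-string functions are those computed by deterministic two-way automata with output, or equivalently by MSO transductions [EH01] or copyless streaming transducers [AČ10]. Each of these definitions refers to a device. We give one that refers only to the function, as the Myhill-Nerode theorem does for languages.

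**Origins.** Bojańczyk [Boj14] found such a definition for functions with *origin information*, where every output position is assigned to an input position. He proved that a function with origins is regular if and only if it has finitely many left and right derivatives. To apply this theorem to a plain function, one must first supply suitable origins. The algebraic characterisation in [BN23] also relies on origins, implicitly. Without origins, theorems in the style of Myhill and Nerode are known for the smaller classes of subsequential functions [Cho77] and rational functions [RS91].

**Protocols.** A candidate for the regular functions was proposed by Yaghoubi, Bojańczyk, Lopez and Stefański [YBLS26], building on work of Hauser about languages. The input is split as $uv$, with $u$ given to Alice and $v$ to Bob. They have unlimited computational power, but exchange only a constant number of bits and strings, and they may concatenate the strings without reading them. The authors conjectured that such protocols compute exactly the regular functions. They proved this for a unary output alphabet. For general alphabets, they proved that regular functions have protocols, and that functions with protocols have linear output size and regular preimages of regular languages.

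**A machine independent characterisation.** Our main result, Theorem 2, proves the conjecture for all alphabets. Origins tell us, for every split $uv$, which parts of the output come from $u$, and these answers are nested as the split moves right. Theorem 2 needs only some decomposition of the output for each split, with no compatibility between splits. The decomposition may even use cancellation in the free group. As a consequence, a two-way automaton that is allowed to output inverse letters computes a regular function whenever all inverse letters cancel.

**The proof.** We first turn the unrelated decompositions into a streaming transducer over the free group (Section 3). We then study cancellation (Section 4). Finally, we find output positions that are never cancelled, and use them to define the function in MSO (Section 5). Two ideas come from earlier work. The congruence in Lemma 6 is modelled on [RS91], with edit distance in place of prefix distance. The principle that origins are essentially determined outside periodic factors appears in [FJLW23], where it is used to compare two given transducers.

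## 1. Regular string-to-string functions

All alphabets are finite. The input alphabet is $\Sigma$ and the output alphabet is $\Gamma$.

**Regular and rational functions.** A function is *regular* if it is computed by a deterministic two-way automaton with output. We allow output on the end markers. The same class is defined by copyless streaming transducers, with or without regular lookahead, and, on nonempty inputs, by MSO transductions [EH01, AČ10]. It is closed under composition, concatenation and case distinction over regular languages.

A function is *rational* if it is computed by an unambiguous one-way automaton with output. Every rational relation contains a rational function with the same domain [Ber79].

A function defined on a regular language is extended by $\varepsilon$ to all other inputs. When a function takes input positions as extra arguments, we encode them by marking letters.

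**MSO interpretations.** In a string-to-string MSO interpretation, the output positions are tuples of input positions of bounded length, taken in finitely many copies. MSO formulas say which tuples are used, how they are labelled and how they are ordered. We use the linear case of the growth theorem for these interpretations.

**Theorem 1** ([Boj23, Section 2]). *A string-to-string MSO interpretation whose outputs have length $O(|w|+1)$ is a regular function.*

**Outputs in the free group.** Let $F$ be the free group on $\Gamma$, with elements written as reduced words. An element is *positive* if it belongs to $\Gamma^*$. A function into $F$ is *$F$-regular* if it is obtained by reducing the outputs of a regular function into $(\Gamma\cup\Gamma^{-1})^*$. These functions are closed under products, inverses, regular case distinction and precomposition with regular functions.

**Protocols.** A protocol [YBLS26] has a fixed number of rounds, in which Alice and Bob alternate. In each round the active party sends a bit, a fresh string, or the concatenation of two earlier string messages. The choice is an arbitrary function of that party's input and of the history, with the contents of all string messages hidden. The protocol computes $f$ if its last message is $f(uv)$ whenever Alice holds $u$ and Bob holds $v$.

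## 2. A machine independent characterisation

**Rank.** For tuples $x=(x_0,\dots,x_k)$ and $y=(y_1,\dots,y_k)$ write
$$x[y]=x_0\,y_1\,x_1\cdots y_k\,x_k .$$
The $x_i$ are called *left blocks* and the $y_i$ *right blocks*.

Let $G$ be $\Gamma^*$ or $F$. A function $g$ on a product $U\times V$ is *separable over $G$* if
$$g(u,v)=x(u)[y(v)]\qquad\text{for some } x:U\to G^{k+1},\quad y:V\to G^k .$$
It has *finite rank over $G$* if $U$ and $V$ can be partitioned into finitely many *colours* so that $g$ is separable over $G$ on every product of two colours. A function $f$ on $\Sigma^*$ has finite rank over $G$ if $(u,v)\mapsto f(uv)$ does. The name is by analogy with the rank of a Hankel matrix. When $G$ is not mentioned, it is $\Gamma^*$. Neither the colours nor the blocks are assumed to be computable.

**Example 1.** Duplication needs a single colour, since it maps $uv$ to $u\cdot v\cdot u\cdot v$. The function that keeps inputs of even length and erases the others has finite rank, with parities as colours.

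**Example 2.** For the identity on $a^*$, take any function $p$ with $0\le p(n)\le n$ and write
$$f(a^nv)=a^{p(n)}\cdot v\cdot a^{n-p(n)} .$$
The output positions covered by left blocks need not be nested as the split moves right. So a witness of finite rank need not come from any origin information.

**Theorem 2** (Machine independent characterisation). *For every function $f:\Sigma^*\to\Gamma^*$, the following conditions are equivalent.*

1. *$f$ is regular.*
2. *$f$ is computed by a protocol.*
3. *$f$ has finite rank.*
4. *$f$ has finite rank over the free group $F$.*

**Corollary 3.** *An $F$-regular function with only positive values is regular.*

Positivity is needed. Consider the function which maps $w$ to $a^n$, where $n$ is the number of $a$'s minus the number of $b$'s in $w$. It is $F$-regular, but the preimage of $\varepsilon$ is not regular.

The next two arguments are easy, and versions of them appear in [YBLS26].

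**Implication from 1 to 3.** Colour $u$ by the behaviour of the two-way automaton on it: the state in which the head first leaves $u$, and, for every state of re-entry, the next exit state or the fact that there is none. Colour $v$ in the same way. The two colours determine the sequence of states in which the head crosses between $u$ and $v$. This sequence has bounded length, because a halting run repeats no configuration. The output between two crossings depends only on $u$ or only on $v$.

The same argument shows that every $F$-regular function has finite rank over $F$. Hence Corollary 3 follows from Theorem 2.

**Equivalence of 2 and 3.** Given a protocol, colour each party's input by a finite table. For every visible history, the table records which bit the party would send, or which two messages it would concatenate, or that it would send a fresh string. The two tables determine the run up to the contents of the fresh strings. So the output is a fixed concatenation of strings, each depending on one input only. Conversely, if $f$ has finite rank, the parties exchange their colours, send their blocks and concatenate them.

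The implication from 3 to 4 is trivial. Its converse is proved in Section 4, and the implication from 3 to 1 in Section 5.

## 3. A streaming transducer over the free group

In this section we show that every function of finite rank is $F$-regular, by a transducer that closely follows the given left blocks.

### 3.1 Simple words and atoms

For $K\ge1$, an element of $F$ is *$K$-simple* if its reduced word is a concatenation of at most $K$ words, each having a period of at most $K$. We use the following facts freely.

- Words of length at most $K$ are $K$-simple. So are factors and inverses of $K$-simple words.
- The product of a $K$-simple and an $L$-simple element is $(K+L)$-simple.
- Attaching a word of period at most $K$ to a $K$-simple word gives a $(K+1)$-simple word.
- The positive $K$-simple words form a regular language, contained in some $z_1^*\cdots z_r^*$ with all $z_i$ primitive.

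Given an ultrafilter on a set $V$, we call its members *large*, and "almost all" means "all in some large set". A function $V\to F$ is *constant* if it is constant on a large set. It is *simple* if, for some $K$, its values are $K$-simple on a large set. A non-constant function exceeds any given length almost everywhere.

We use compactness of the space of ultrafilters in two forms. If every ultrafilter on $V$ contains a member of some family of sets, then finitely many members cover $V$. If for every pair of ultrafilters on $U$ and $V$ a family contains a product of two large sets, then finitely many members cover $U\times V$.

A *type* is a word $z\in\Gamma^*$ that is primitive or empty. The empty type is also called *free*. An element of $F$ is *admissible* for $z$ if it commutes with $z$. So everything is admissible for the free type, while the admissible elements for a primitive $z$ form the cyclic group $\langle z\rangle$.

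Fix an ultrafilter on $V$. An *atom of primitive type $z$* is a non-constant function $V\to z^*$. An *atom of free type* is a function $V\to\Gamma^*$ that is not simple.

**Lemma 4.** *Every function $V\to\Gamma^*$ agrees on a large set with a product of fixed positive words and atoms.*

*Proof.* If the function is not simple, it is an atom. Otherwise it has the form $z_1^{n_1(v)}\cdots z_r^{n_r(v)}$ on a large set, and each factor is constant or an atom. ∎

**Lemma 5.** *Let $Z=(Z_1,\dots,Z_r)$ be atoms, and let $s,s'\in(\Gamma^*)^{r+1}$. If $s[Z(v)]=s'[Z(v)]$ for almost all $v$, then $s[\zeta]=s'[\zeta]$ for every tuple $\zeta$ admissible for the types of $Z$.*

*Proof.* We use induction on $r$, the case $r=0$ being trivial. By symmetry, assume $s_0'=s_0g$ with $g$ positive.

Suppose that $g\neq\varepsilon$. For almost all $v$, the word $Z_1(v)$ is a prefix of $gZ_1(v)$, and hence of $g^\omega$. Therefore $Z_1$ is simple, and has a primitive type $z$. Since $Z_1$ is unbounded, $z^\omega=g^\omega$, and so $g\in z^*$.

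Thus, whether or not it is empty, $g$ commutes with every admissible value of the first atom. Move $g$ across this atom into $s_1'$, cancel $s_0$ and the atom on both sides, and apply the induction hypothesis. ∎

### 3.2 The states

Let $f$ have finite rank. Write $u\approx u'$ if the edit distance between $f(uv)$ and $f(u'v)$ is bounded as $v$ ranges over $\Sigma^*$. This is a right congruence. It has finite index, because prefixes of the same colour are equivalent. We call its equivalence classes simply *classes*. We write $[u]$ for the class of $u$, and $Aa$ for the class of $ua$ when $u\in A$.

**Lemma 6.** *For every class $A$ there is a finite partition of $\Sigma^*$ such that $(u,v)\mapsto f(uv)$ is separable over $\Gamma^*$ on $A\times B$ for every part $B$.*

*Proof.* Choose representatives $u_1,\dots,u_r$ of the colours contained in $A$. Consider a suffix $v$. All bounds below are independent of $v$.

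Each $f(u_sv)$ is obtained from $f(u_1v)$ by boundedly many insertions and deletions. It also has a given factorisation, whose left blocks are bounded in number and length. Remove from $f(u_1v)$ every letter which, for some $s$, is deleted or ends up in a left block. Also cut the word wherever, for some $s$, there is an insertion or an empty left block.

What remains is a tuple $y$ of boundedly many nonempty factors. For every $s$ we have $f(u_sv)=c_s[y]$, where $c_s$ is a tuple of words of bounded length. Every left block of $f(u_sv)$ lies inside a coordinate of $c_s$.

Partition the suffixes according to their colour, the tuples $c_s$, and the locations of the left blocks in these tuples. There are finitely many parts. If $u$ has the colour of $u_s$, then $f(uv)$ arises from $f(u_sv)$ by replacing the left blocks. On a fixed part, this turns $c_s$ into a tuple that depends only on $u$. ∎

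Take any ultrafilter on $\Sigma^*$. By Lemma 6, it contains a set $B$ such that $f(uv)$ is separable on $A\times B$ for all classes $A$. Apply Lemma 4 to the right blocks and shrink $B$ accordingly. Move the fixed words into the left blocks, and put empty left blocks between adjacent atoms. Now every right block is an atom.

By compactness, finitely many such sets cover $\Sigma^*$. We obtain a finite cover $\mathcal B$, in which every $B$ comes with an ultrafilter containing it, and positive tuples such that
$$f(uv)=x^B(u)\,[\,y^{A,B}(v)\,]\qquad\text{for }u\in A,\ v\in B. \tag{1}$$
Each coordinate of $y^{A,B}$ is an atom for the ultrafilter of $B$. A tuple is *admissible for $(A,B)$* if it is admissible for the types of these atoms. In particular, $y^{A,B}(v)$ is admissible for every $v\in B$.

For a letter $a$ and $B\in\mathcal B$, choose $\delta(a,B)\in\mathcal B$ that contains $av$ for almost all $v$, with respect to the ultrafilter of $B$.

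### 3.3 The transitions

A *substitution* is a tuple of words over $\Gamma\cup\Gamma^{-1}$ and variables $y_1,\dots,y_l$, in whose concatenation the variables occur exactly once each, in this order.

**Lemma 7.** *Let $A$ be a class, $a$ a letter, $B\in\mathcal B$ and $B'=\delta(a,B)$. There is a substitution $\sigma=\sigma_{A,a,B}$ which maps tuples admissible for $(Aa,B)$ to tuples admissible for $(A,B')$, and satisfies*
$$x^{B'}(u)[\sigma(y)]=x^B(ua)[y]\qquad\text{for all }u\in A\text{ and all admissible }y. \tag{2}$$

*Proof.* We use the ultrafilter of $B$. For almost all $v$ and all $u\in A$, equation (1) gives two factorisations of $f(uav)$:
$$x^{B'}(u)[y^{A,B'}(av)]=x^B(ua)[y^{Aa,B}(v)].$$

Fix one $u\in A$, and intersect each block of the first factorisation with each block of the second. The pattern of nonempty intersections is the same for almost all $v$. An intersection with a left block has bounded length, so it is constant. Apply Lemma 4 to the other intersections.

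This gives a tuple of atoms $Z$, and substitutions $P,Q$ in the same variables and without inverse letters, such that
$$y^{A,B'}(av)=P(Z(v)),\qquad y^{Aa,B}(v)=Q(Z(v))$$
for almost all $v$. These equalities do not mention $u$. Hence, by Lemma 5,
$$x^{B'}(u)[P(\zeta)]=x^B(ua)[Q(\zeta)]$$
for every $u\in A$ and every $\zeta$ admissible for $Z$.

The tuples $P(\zeta)$ and $Q(\zeta)$ are admissible too. Indeed, a coordinate of type $z$ commutes with $z$ when $\zeta=Z(v)$, and Lemma 5 applies to this commutation equation.

It remains to solve $Q(\zeta)=y$ for a given admissible $y$. For each coordinate $j$, choose an atom $Z_h$ occurring in $Q_j$, of free type if coordinate $j$ is free. This is possible because coordinate $j$ of $y^{Aa,B}$ is non-constant, and is not simple if it is free. Give all unchosen atoms the value $\varepsilon$. Then $Q_j(\zeta)=c\,\zeta_h\,d$ for fixed words $c,d$, and we put
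$$\zeta_h=c^{-1}y_jd^{-1}.$$

This value is certainly admissible if $Z_h$ is free. Otherwise $Z_h$ has a primitive type $z'$, coordinate $j$ has a primitive type $z$, and $c\langle z'\rangle d\subseteq\langle z\rangle$. Then $cz'c^{-1}$ lies in $\langle z\rangle$ and is not a proper power, so it equals $z^{\pm1}$. Hence $c\langle z'\rangle d=\langle z\rangle$, and $\zeta_h$ is again admissible. We take $\sigma(y)=P(\zeta)$. ∎

**The transducer.** Let $B(\varepsilon)$ be a member of $\mathcal B$ containing $\varepsilon$, and define
$$B(av)=\delta(a,B(v)),\qquad Y^A(\varepsilon)=y^{A,B(\varepsilon)}(\varepsilon),\qquad Y^A(av)=\sigma_{A,a,B(v)}\big(Y^{Aa}(v)\big).$$
We do not claim that $v\in B(v)$. Nevertheless, by (1), (2) and induction on $v$, the tuple $Y^A(v)$ is admissible for $(A,B(v))$, and
$$f(uv)=x^{B(v)}(u)\,[\,Y^{A}(v)\,]\qquad\text{for all }u\in A. \tag{3}$$

Next we define *registers* $X^B(u)$. Put $X^B(\varepsilon)=x^B(\varepsilon)$. To define $X^B(ua)$, expand the expression
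$$X^{\delta(a,B)}(u)\,[\,\sigma_{[u],a,B}(y)\,]$$
with $y$ a tuple of variables, and read off the products before, between and after the variables. By (2) and induction on $u$,
$$X^B(u)[y]=x^B(u)[y]\qquad\text{for all admissible }y. \tag{4}$$

The updates of $X$ are copyless, and they are chosen by a left-to-right and a right-to-left finite automaton. So every coordinate of $X^B$ is $F$-regular. The same holds for $Y^A$, reading the input backwards. By (3) and (4),
$$f(w)=X^{B(\varepsilon)}(w)\,[\,Y^{[w]}(\varepsilon)\,]. \tag{5}$$
In particular, $f$ is $F$-regular and has linear output size.

## 4. Cancellation

We start with an observation. Suppose that a product of reduced words contains at most $K$ inverse letters in total. Reducing it cancels at most $K$ pairs of letters. Each factor therefore loses only a prefix and a suffix, of total length at most $K$.

**Lemma 8.** *Let $x:U\to F^{k+1}$ and $y:V\to F^k$ be such that $x(u)[y(v)]$ is always positive. Fix ultrafilters on $U$ and $V$. There are $y':V\to F^k$ and a number $K$ such that the following hold on a product of large sets.*

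- *(a) $x(u)[y'(v)]=x(u)[y(v)]$.*
- *(b) The tuple $y'(v)$ contains at most $K$ inverse letters.*
- *(c) If $x$ has only positive values, then for every $i$ such that $x_i$ is not simple,*
$$x_0y_1'\cdots x_{i-1}y_i'=x_0y_1\cdots x_{i-1}y_i .$$

*Proof.* Among the functions $y'$ that satisfy (a) and (c) on some product of large sets, choose one with the fewest non-constant coordinates. If $y_i'$ and $y_j'$ are consecutive non-constant coordinates, the *bridge* between them is
$$b(u)=x_i(u)\,y_{i+1}'\cdots y_{j-1}'\,x_{j-1}(u),$$
where the constant coordinates are replaced by their values.

Suppose that $g(v)\in F$ is such that $g'(v)=b(u)^{-1}g(v)b(u)$ is independent of $u$, for $u$ in a fixed large set. A *shift* replaces $y_i',y_j'$ by $y_i'g,\ g'^{-1}y_j'$. It preserves (a).

If $b$ is simple, a shift also preserves (c). Indeed, it changes only the products that end just before one of $x_i,\dots,x_{j-1}$. When $x$ is positive, each of these blocks is a factor of $b$ up to boundedly many letters, so each of them is simple.

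No bridge is constant. If a bridge had the constant value $d$, the shift by $g=dy_j'd^{-1}$ would make $y_j'$ constant, contradicting the choice of $y'$.

Call a bridge *cyclic* if almost all its values lie in a coset $Cd$ of a maximal cyclic subgroup $C$. The subgroup is unique, since the bridge is not constant. A cyclic bridge is simple, and it allows shifts by arbitrary elements $g(v)\in C$. For each $v$, choose shifts across all the cyclic bridges so as to minimise the total length of $y'(v)$. From now on, $y'$ denotes the result. By the minimality in our first choice, no coordinate has become constant.

Consider a bridge $b$ between $y_i'$ and $y_j'$. Along the ultrafilter, the words $y_i'(v)^{-1}$ and $y_j'(v)$ converge to infinite reduced words $\xi$ and $\eta$. We claim that
$$b(u)\,\eta\neq\xi\qquad\text{for almost all }u. \tag{6}$$

Suppose instead that equality holds for almost all $u$, and let $d$ be one of the corresponding values of $b$. Then $b(u)d^{-1}$ fixes $\xi$ for almost all $u$. Since $b$ is not constant, the stabiliser of $\xi$ is nontrivial. In a free group, such a stabiliser is a maximal cyclic subgroup $\langle z\rangle$, with a generator satisfying $z^n\to\xi$. So the bridge is cyclic, with this subgroup.

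Left multiplication by $z^{-1}$ shortens every word that shares a long enough prefix with $\xi$. Likewise, left multiplication by $d^{-1}z^{-1}d$ shortens every word that shares a long enough prefix with $\eta=d^{-1}\xi$. Hence, for almost all $v$, the shift by $z$ shortens both $y_i'(v)$ and $y_j'(v)$. This contradicts minimal length, and proves (6).

Now fix one $u$ in the large set where (a) holds, such that $b(u)\eta\ne\xi$ for every bridge. For almost all $v$, the cancellation across each bridge is bounded, while the non-constant coordinates of $y'(v)$ are longer than any given bound. So all but boundedly many letters of $y'(v)$ survive in $x(u)[y'(v)]$. This product is positive, which proves (b). ∎

**Implication from 4 to 3.** This is a special case of the following statement.

**Proposition 9.** *A function $U\times V\to\Gamma^*$ of finite rank over $F$ has finite rank over $\Gamma^*$.*

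*Proof.* We may assume that the function is separable over $F$. Fix ultrafilters on $U$ and $V$. Apply Lemma 8 to the right blocks. Then restrict to the large sets obtained, and apply it to the left blocks, with the roles of $U$ and $V$ exchanged.

On a product of large sets, the function is now a product of factors that each depend on one argument and together contain at most $K$ inverse letters. Shrink the large sets so that each factor is either constant, or has length above $2K+2$ and a fixed prefix and suffix of length $K+1$. The same cancellations then take place for all arguments. What is left of each factor is positive and still depends on one argument.

By compactness, finitely many products on which the function is separable over $\Gamma^*$ cover $U\times V$. Their sides generate the required partitions. ∎

In particular, an $F$-regular function with positive values has finite rank. The next lemma therefore applies to such functions. Item (a) and the unary case of (c) are due to [YBLS26]; we include short proofs.

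**Lemma 10.** *Let $g:\Sigma^*\to\Gamma^*$ have finite rank.*

- *(a) Preimages of regular languages under $g$ are regular.*
- *(b) If $\psi$ is a rational function on $\Gamma^*$, then $\psi\circ g$ has finite rank.*
- *(c) If, for some $K$, all values of $g$ are $K$-simple, then $g$ is regular.*

*Proof.* Given a finite automaton over $\Gamma$, refine the colours of prefixes and suffixes by the images of all their blocks in its transition monoid. The colour of $u$ then determines the set of $v$ for which $g(uv)$ is accepted. This proves (a).

If the automaton is an unambiguous transducer for $\psi$, the two colours determine the states of the accepting run at all block boundaries. The output on each block then depends on that block only. This proves (b).

For (c), assume first that $g$ has unary outputs. Apply Section 3 to $g$, and take exponent sums in (5). This expresses $|g(w)|$ as the weight of the unique accepting path over $w$ in an automaton with integer weights. Its states are the pairs $(A,B)$, and it has initial, transition and final weights.

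Trim this automaton. Let $\pi(q)$ be the least weight of a path from an initial state to $q$, including the initial weight. The minimum exists because all accepting paths have nonnegative weight. Add $\pi(q)-\pi(q')$ to each transition from $q$ to $q'$. Subtract $\pi$ from the initial weights and add it to the final ones. All weights become nonnegative, and the weights of accepting paths are unchanged. So $g$ is rational.

In general, the values of $g$ lie in some $z_1^*\cdots z_r^*$. By uniformisation of rational relations, there are rational functions that compute, in unary, the exponents of one decomposition $z_1^{n_1}\cdots z_r^{n_r}$ of each such word. By (b) and the unary case, these exponents are regular functions of the input of $g$. Hence $g$ is regular. ∎

## 5. From finite rank to regularity

We now prove the implication from 3 to 1. Let $f$ have finite rank, and use the notation of Section 3. We assume that $\Gamma$ contains two letters $\diamond$ and $\#$ which occur in no output of $f$. They then occur in none of the tuples $x^B(u)$ or $X^B(u)$, and in no type or substitution.

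### 5.1 Deep cuts

A *cut* of a positive tuple $x$ is an index $i$ together with a factorisation $x_i=PS$. Cuts are ordered first by index and then by position. A cut is *$K$-deep* if neither $P$ nor $S$ is $K$-simple. Its *value under $y$* is
$$x_0y_1\cdots x_{i-1}y_i\,P .$$
Call a tuple $y$ *valid* for $(A,B)$ if it is admissible and $x^B(u)[y]$ is positive for all $u\in A$. By (3), the tuple $Y^A(v)$ is valid for $(A,B(v))$.

**Lemma 11.** *There is a number $K$ with the following property. If $u\in A$ and $y$ is valid for $(A,B)$, then the values under $y$ of the $K$-deep cuts of $x^B(u)$ are prefixes of $x^B(u)[y]$. Later cuts have strictly longer values.*

*Proof.* Fix $A$ and $B$. Apply Lemma 8 with $U=A$, with $V$ the set of valid tuples, and with any pair of ultrafilters. Enlarge the resulting $K$ and shrink the large subset of $A$, so that every simple block is $K$-simple on this subset.

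A $K$-deep cut then lies in a block that is not simple. By (c), it has the same value under $y'$ as under $y$. Both of its sides are longer than $K$. By (b) and the observation at the start of Section 4, the two letters adjacent to the cut survive the reduction of $x^B(u)[y']$. This gives the conclusion on a product of large sets.

By compactness, finitely many such products cover $U\times V$. Take the largest $K$, over these products and over all $A$ and $B$. ∎

Fix such a $K$, at least as large as the length of every type.

The blocks $x^B(u)$ need not be computable. The next lemma recovers them from the registers, up to periodic ends. For fixed $(A,B)$, let $z_1,\dots,z_k$ be the types of the right blocks, put $z_0=z_{k+1}=\varepsilon$, and omit the superscript $B$.

**Lemma 12.** *There is a constant $C$ such that, for $u\in A$ and $n=C(|u|+1)$, the padded registers*
$$\hat X_i(u)=z_i^{\,n}\,X_i(u)\,z_{i+1}^{\,n}$$
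*have the form $z_i^{\,p}\,x_i(u)\,z_{i+1}^{\,q}$ with $p,q\ge0$. Moreover, for all admissible $y$,*
$$X_0y_1\cdots X_{i-1}y_i\,z_i^{\,p-n}=x_0y_1\cdots x_{i-1}y_i .$$

*Proof.* Vary $y_1$ in (4), keeping the other coordinates fixed. We see that $y_1^{-1}(x_0^{-1}X_0)y_1$ does not depend on $y_1$. So $x_0^{-1}X_0$ commutes with all admissible values of $y_1$, and is therefore a power $z_1^{s_1}$. For the free type, this uses that $F$ has trivial centre.

Move this power across $y_1$, cancel $x_0y_1$, and repeat. We obtain integers $s_i$ with
$$X_i=z_i^{-s_i}x_iz_{i+1}^{s_{i+1}},\qquad X_0y_1\cdots X_{i-1}y_i=x_0y_1\cdots x_{i-1}y_i\,z_i^{s_i},$$
where $s_i=0$ if $z_i=\varepsilon$.

The registers have length $O(|u|+1)$. So do the blocks $x_i(u)$, which are factors of $f(uv)$ for a fixed $v\in B$. By induction on $i$, we get $|s_i|=O(|u|+1)$. Choose $C$ so that $|s_i|\le n$, and put $p=n-s_i$ and $q=n+s_{i+1}$. ∎

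### 5.2 Marks

Let $\ell=2K+3$. Call block $i$ *long* if
$$\hat X_i(u)=PMS,$$
where $P$ is the shortest prefix that is not $\ell$-simple and $S$ is the shortest such suffix. Thus both must exist and must not overlap. Otherwise the block is *short*, and $\hat X_i(u)$ is $(2\ell+2)$-simple.

The padding on each side has period at most $K$. Hence, in a long block, the positions after $P$ and before $S$ are $(2K+2)$-deep cuts of $x_i(u)$. We call them the *left* and *right cut* of the block.

The function $\hat X_i$ is $F$-regular and positive, so it has finite rank. By Lemma 10(a), being long is a regular property of $u$. The words $P$ and $S$ are rational functions of $\hat X_i(u)$, and they are $(\ell+1)$-simple. By Lemma 10(b) and (c), they are regular functions of $u$.

Now fix an input $w$. For a *time* $t\in\{0,\dots,|w|\}$, write $w=u_tv_t$ with $|u_t|=t$, and put
$$A_t=[u_t],\qquad B_t=B(v_t),\qquad X^t=X^{B_t}(u_t),\qquad Y^t=Y^{A_t}(v_t).$$
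A *mark* consists of a time $t$, a long block at that time, and one of its two cuts. The set of marks is MSO-definable. The *value* of a mark is the value of its cut under $Y^t$. By Lemma 11, it is a prefix of $f(w)$. By Lemma 12, it equals
$$X^t_0Y^t_1\cdots X^t_{i-1}Y^t_i\,z_i^{-n}R, \tag{7}$$
where $R=P$ for a left cut and $R=\hat X_iS^{-1}$ for a right cut. So the value is an $F$-regular function of $w$ and the mark.

**Lemma 13.** *The prefix order on values of marks is MSO-definable.*

*Proof.* Let $\mu$ be a mark in block $i$ at time $t$, and let $\mu'$ be a mark at time $t'\ge t$. We show that it is a regular property of $(w,\mu,\mu')$ whether the value of $\mu$ is shorter than, equal to, or longer than that of $\mu'$.

Write $x$ and $x'$ for the left blocks at times $t$ and $t'$. Primes on $z$, $n$ and $\hat X$ also refer to time $t'$. Let $\sigma$ be the composition of the substitutions used between the two times, so that $Y^t=\sigma(Y^{t'})$.

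The updates are copyless, so register $i$ at time $t$ ends up inside one register at time $t'$:
$$X^{t'}_j=\gamma\,X^t_i\,\gamma'.$$
A finite automaton can find $j$, and $\gamma$ is an $F$-regular function of $(w,t,t')$. By the definition of the registers and Lemma 12, for every $y$ admissible at time $t'$, the value of the cut of $\mu$ under $\sigma(y)$ is
$$x_0'y_1\cdots x'_{j-1}y_j\,g, \tag{8}$$
where $g$ does not depend on $y$ and does not contain $\diamond$.

*Claim: $g$ is a prefix of $x_j'$, and it defines a $K$-deep cut.*

The cut of $\mu$ is $(2K+2)$-deep. So we can write $x_i=P_1P_2S_2S_1$, with the cut between $P_2$ and $S_2$, such that $P_1,S_1$ are not $K$-simple and $P_2,S_2$ are not $(K+1)$-simple. To do this, take $P_1$ and $S_1$ as short as possible.

Let $y$ have $\diamond$ in every free coordinate and $z^N$ in every coordinate of primitive type $z$. This tuple is positive and admissible. By (2), the tuple $\sigma(y)$ is valid at time $t$.

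Apply Lemma 11 to the three cuts after $P_1$, after $P_2$ and after $S_2$. It gives an occurrence of $P_2S_2$ in the positive word
$$x[\sigma(y)]=x'[y].$$
By (8), the two ends of this occurrence are displaced from the start of $x'_j$ by $gP_2^{-1}$ and $gS_2$. These displacements do not depend on $N$ and do not contain $\diamond$. So for large $N$ the occurrence lies inside the factor
$$(z'_j)^N\,x_j'\,(z'_{j+1})^N.$$
Neither $P_2$ nor $S_2$ is $(K+1)$-simple. Hence the position between them lies in $x_j'$, and neither side of it in $x'_j$ is $K$-simple. This proves the claim.

Take $y=Y^{t'}$ in (8). The value of $\mu$ is then the value of a $K$-deep cut in block $j$ at time $t'$. By Lemma 11, it suffices to compare this cut with the cut of $\mu'$. If they lie in different blocks, we compare the indices.

Otherwise, insert $\#$ into $\hat X'_j$ at the cut given by $g$. The resulting word is
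$$D\,\#\,D^{-1}\hat X_j',\qquad\text{where } D=(z_j')^{n'}\,\gamma\,z_i^{-n}R,$$
with $R$ as in (7). It is positive, and it is an $F$-regular function of $(w,\mu,\mu')$. A finite automaton reading this word can compare the position of $\#$ with the cut of $\mu'$, since that cut is defined by a regular condition on $\hat X_j'$. Proposition 9 and Lemma 10(a) complete the proof. ∎

Add an initial mark with value $\varepsilon$ and a final mark with value $f(w)$. Order all marks by their values, breaking ties in a fixed MSO-definable way. The *gap* between consecutive marks with values $g$ and $h$ is the positive word $g^{-1}h$.

**Lemma 14.** *There is a number $L$, independent of $w$, such that all gaps are $L$-simple.*

*Proof.* The *start* of block $i$ at time $t$ is the element $X^t_0Y^t_1\cdots X^t_{i-1}Y^t_i$ of $F$. Its *end* is the start multiplied by $X^t_i$. The displacement from $g$ to $h$ is $g^{-1}h$. For one constant $L_0$, the following displacements are $L_0$-simple:

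- from the start to the end of a short block;
- from the start of a long block to the value of its left mark;
- from the value of the right mark of a long block to its end.

For $t\ge1$, each register at time $t$ is a product of boundedly many registers at time $t-1$ and words from a fixed finite set. Since $Y^{t-1}$ is obtained from $Y^t$ by the same substitution, the starts and ends of these constituents are the corresponding partial products, taken from the start of the register at time $t$.

Choose $L$ sufficiently large in terms of $L_0$ and these bounds. A *walk* is a sequence of values of marks in which all consecutive displacements are $L$-simple. We show by induction on $t$ that the two marks of each long block at time $t$ are joined by a walk.

For $t=0$ there are finitely many possible blocks, so one step suffices. For $t\ge1$, go back from the left mark to the start of the block. Pass through its constituents in order, and then go back from its end to its right mark. Each long constituent is traversed by the induction hypothesis. Between two visits to marks we use boundedly many fixed words and displacements from the list above, so this is one step of a walk.

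The same argument applied to (5) gives a walk from $\varepsilon$ to $f(w)$. All its elements are values of marks, and hence prefixes of $f(w)$. Every nonempty gap is therefore spanned by one step of this walk, and is a factor of an $L$-simple word. ∎

**End of the proof.** By Lemma 13, the order on marks and its successor relation are MSO-definable. By (7), the gap between consecutive marks is an $F$-regular function of $w$ and the two marks. It is positive, and it is $L$-simple by Lemma 14. By Proposition 9 and Lemma 10(c), it is a regular function of the marked input. It is therefore given by an MSO transduction, with the first of the two marks as a parameter.

The word $f(w)$ is the concatenation of the gaps. For nonempty $w$, its positions can thus be represented as pairs consisting of a mark and a copy of an input position. The pairs are ordered first by the mark and then by the order inside the gap. This is an MSO interpretation. The output size is linear by (5), so Theorem 1 gives a two-way automaton for $f$ on nonempty inputs. The empty input is handled as a separate case. This completes the proof of Theorem 2. ∎

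## 6. Further work

The construction depends on choices of ultrafilters and, unlike the one in [Boj14], it does not produce a canonical transducer. The applications of the canonical transducer in that paper, namely learning and deciding first-order definability, therefore do not carry over directly. Whether they can be obtained without origins is left open here.
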